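\documentclass[12pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pos}{\mathcal{P}}
\newcommand{\CUT}{\mathrm{CUT}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\conv}{\mathrm{conv}}

\begin{document}

\title{Counting the facets of the cut polytope\\
and the extreme $k$-additive capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cut polytope of the complete graph on $n$ vertices has dimension
$d=\binom n2$. It is a long-standing candidate for a $0/1$-polytope whose number
of facets grows faster than exponentially in $d$. We prove that it has
$2^{\Theta(n^2\log n)}$ facets, and at least $(d/11)^{d/2}$ of them for large
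$n$. The proof works with nonnegative set functions of degree two, and stores
almost $n$ arbitrary linear orders in the M\"obius transform of a single extreme
function. As consequences, there are $2^{\Theta(n^2\log n)}$ tight Bell
correlation inequalities with $n$ settings per party, and for every fixed
$k\geq3$ the polytope of $k$-additive capacities on $n$ elements has
$2^{\Theta(n^k\log n)}$ vertices.
\end{abstract}

\section{Introduction}
The cut polytope $\CUT_n$ is the convex hull of the incidence vectors of the
cuts of the complete graph on $n$ vertices. Its facets are the irredundant
inequalities of the maximum cut problem, and they also describe which pairwise
correlations of two-valued random variables are possible \cite{dela97,pit91}.
Many families of facets have been found, but complete lists exist only for very
small $n$. The problem we consider is to estimate the number $f_n$ of facets in
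terms of $n$, or of the dimension $d=\binom n2$.

A volume argument of B\'ar\'any shows that a $d$-dimensional $0/1$-polytope has
at most $2^{O(d\log d)}$ facets (see \cite{zie00}, and \cite{flkaro00} for a
refinement). Ziegler \cite{zie00} discussed whether a superexponential number is
possible, with the cut polytopes as natural candidates. Existence was settled
by B\'ar\'any and P\'or \cite{bapo01}, who found random $0/1$-polytopes with
$(cd/\log d)^{d/4}$ facets. Gatzouras, Giannopoulos and Markoulakis
\cite{gagima05,gagima07} raised this to $(cd/\log d)^{d/2}$. These probabilistic
arguments do not apply to $\CUT_n$, for which, to our knowledge, no lower bound
superexponential in $d$ was available.

We will show that
\[
\tfrac12 n^2\ln n-O(n^2)\ \leq\ \ln f_n\ \leq\ \tfrac34 n^2\ln n+O(n^2).
\]
Thus the cut polytope has superexponentially many facets, and even more than the
above bounds guarantee for random polytopes. This determines the order of
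$\ln f_n$. We do not determine its leading constant.

\medskip

The result settles the order of growth in two other counting problems.
\begin{itemize}
\item The first is the number of tight Bell correlation inequalities for two
parties with $n$ two-valued measurements each (see \cite[Chapter 11]{ausz17}).
\item The second is the number of vertices of the polytope of $k$-additive
capacities, a model introduced by Grabisch \cite{gra97} for decision making with
interacting criteria. Miranda, Combarro and Gil \cite{micogi06} showed that the
vertices are $\{0,1\}$-valued when $k=2$, in which case there are $n^2$ of them,
and that other vertices appear when $k\geq3$. See also \cite{comi10}.
\end{itemize}

\medskip

Section 2 collects the facts we need on set functions and polyhedra. Section 3
defines rigid matrices, shows that each of them extends to a facet, and
constructs many of them. Section 4 deduces the bounds on $f_n$, and Section 5
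treats $k$-additive capacities.

\medskip

We write $[n]:=\{1,\ldots,n\}$, and we drop the braces around singletons and
pairs. For a vector $h$ and a set $S$ of indices, $h(S):=\sum_{e\in S}h_e$.

\section{Preliminaries}

\subsection{Set functions and the M\"obius transform}
Let $N$ be a finite set. A function $Q:2^N\to\R$ has a unique expansion
$Q(S)=\sum_{B\subseteq S}m^Q(B)$, and $m^Q$ is its \emph{M\"obius transform}. If
sets are identified with $0/1$-vectors, $Q$ is the multilinear polynomial with
coefficients $m^Q(B)$. The \emph{degree} of $Q$ is the degree of this
polynomial. The \emph{derivative} of $Q$ with respect to $e\in N$ is
\begin{equation}
\label{eq:der}
\Delta_eQ(S):=Q(S\cup e)-Q(S)=\sum_{B\subseteq S}m^Q(B\cup e),
\qquad S\subseteq N\setminus e.
\end{equation}

A \emph{capacity} is a set function $\nu$ with nonnegative derivatives such that
$\nu(\emptyset)=0$ and $\nu(N)=1$. It is \emph{$k$-additive} if its degree is at
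most $k$.

\subsection{Marginal vectors}
By a \emph{matrix on $E$} we always mean a real symmetric matrix
$\kappa=(\kappa_{ef})_{e,f\in E}$ with zero diagonal. It is \emph{positive} if
all its off-diagonal entries are positive. We put
\[
\kappa_e(S):=\sum_{f\in S}\kappa_{ef},\qquad
v_\kappa(S):=\sum_{ef\subseteq S}\kappa_{ef}.
\]
Let $\pi$ be a linear order on a subset $A\subseteq E$, and let $\pi_{<e}$ be the
set of predecessors of $e$. The \emph{marginal vector} of $\pi$ is given by
\[
g^\pi_e(\kappa):=\kappa_e(\pi_{<e}),\qquad e\in A.
\]
These vectors are the gradients of the linear pieces of the Choquet integral
with respect to the restriction of $v_\kappa$ to $A$. The next lemma is the
quadratic case of a classical result of Edmonds \cite{edm70} and Shapley
\cite{sha71}.

\begin{lemma}
\label{lem:marg}
Let $\kappa$ be nonnegative, and write $g^\pi=g^\pi(\kappa)$. Then
$g^\pi(T)\geq v_\kappa(T)$ for all $T\subseteq A$, with equality if $T$ is an
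initial segment of $\pi$. If $\kappa$ is positive on $A$, then different orders
on $A$ have different marginal vectors.
\end{lemma}
\begin{proof}
The difference $g^\pi(T)-v_\kappa(T)$ is the sum of the $\kappa_{ef}$ such that
$e\in T$, $f\in A\setminus T$ and $f$ precedes $e$. This sum is empty exactly when
$T$ is an initial segment. In the positive case, $g^\pi$ therefore determines the
initial segments of $\pi$.
\end{proof}

\subsection{Facets and extreme functions}
Let $\Pos(N)$ be the cone of nonnegative set functions on $N$ of degree at most
2. Its elements are the affine functions which are nonnegative on the
\emph{correlation polytope}
\[
\conv\big\{\big((x_e)_{e\in N},(x_ex_f)_{ef\subseteq N}\big)\ \big|\
x\in\{0,1\}^N\big\}.
\]
This polytope is full-dimensional and affinely isomorphic to $\CUT_{|N|+1}$
\cite{des90}. Hence $f_{|N|+1}$ \emph{is the number of extreme rays of}
$\Pos(N)$. This point of view is developed by Boros and Hammer \cite{boha93}.

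A nonzero element of an extreme ray is called \emph{extreme}. We use two standard
properties of a pointed cone defined by finitely many linear inequalities.
\begin{itemize}
\item[(P1)] Each element $Q$ is a finite sum of extreme elements. Any defining
inequality which is tight at $Q$ is tight at each summand.
\item[(P2)] Suppose that $Q$ is extreme, that $R$ lies in the cone, and that
every defining inequality tight at $Q$ is tight at $R$. Then $R$ is a multiple of
$Q$, because $Q-\epsilon R$ lies in the cone for small $\epsilon>0$.
\end{itemize}

Our upper bounds rest on the following simple form of B\'ar\'any's argument.
\begin{lemma}
\label{lem:vol}
A full-dimensional $0/1$-polytope $P\subseteq\R^d$ has at most
$(d+1)!\,\vol(P)\leq(d+1)!$ facets.
\end{lemma}
\begin{proof}
Triangulate $P$ without new vertices. Each $d$-simplex has volume at least
$1/d!$, so there are at most $d!\,\vol(P)$ of them. Each facet hyperplane of $P$
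is spanned by one of the $d+1$ facets of one of these simplices.
\end{proof}

\section{Rigid matrices}

\subsection{Definition and main property}
To show that a given function is extreme, one has to control all its
coefficients. We avoid this by prescribing the quadratic coefficients on a large
subset $E$ only, and letting (P1) supply the others. The prescribed coefficients
will be tied together by linear equations of the following kind.

\begin{definition}
A \emph{relation} on $E$ consists of pairwise disjoint sets
$A,J_0,\ldots,J_s\subseteq E$, with $s\leq|E|$, and of linear orders
$\pi_0,\ldots,\pi_s$ on $A$. A matrix $\kappa$ \emph{satisfies} the relation if,
for every $e\in A$, the number
\[
\kappa_e(J_i)+g_e^{\pi_i}(\kappa)
\]
does not depend on $i\in\{0,\ldots,s\}$. A nonzero nonnegative matrix $\kappa$ is
\emph{$t$-rigid} if there is a family of at most $t$ relations whose common
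solutions, among all real matrices on $E$, are exactly the multiples of $\kappa$.
\end{definition}

A single relation may comprise of the order of $|E|^2$ equations. The point of
the next result is that it can be enforced with only $O(\sqrt{|E|})$ additional
elements.

\begin{proposition}
\label{prop:lift}
Let $\kappa$ be a $t$-rigid matrix on $E$, let $p:=\lceil\sqrt{|E|}\,\rceil$, and
let $Y$ be a set disjoint from $E$ with $|Y|\geq2t(p+1)$. Then there is an extreme
function $R\in\Pos(E\cup Y)$ such that
\[
m^R(ef)=-\kappa_{ef}\qquad\text{for all pairs }ef\subseteq E.
\]
\end{proposition}
\begin{proof}
We first attach a vector $h^y\in\R^E$ to each $y\in Y$. Fix
$H>\max_e\kappa_e(E)$. For each of the relations that make $\kappa$ rigid, reserve
its own $2(p+1)$ elements of $Y$. The unreserved elements get $h^y=0$.

Consider one relation $(A,(J_i),(\pi_i))$, with reserved elements
$u_0,\ldots,u_p$ and $w_0,\ldots,w_p$. For $e\in A$, let $\theta_e$ be the common
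value of $\kappa_e(J_i)+g^{\pi_i}_e(\kappa)$. Since $s\leq p^2$, we can choose
distinct pairs $(a_i,b_i)\in[p]^2$ for $i=1,\ldots,s$. We choose the vectors so
that, for all $a,b\in\{0,\ldots,p\}$,
\begin{equation}
\label{eq:field}
h^{u_a}_e+h^{w_b}_e=
\begin{cases}
\theta_e & \text{if } e\in A,\\
H\,(1-2\cdot\mathbf 1_{a=0}-2\cdot\mathbf 1_{b=0}) & \text{if } e\in J_0,\\
H\,(3-2\cdot\mathbf 1_{a=a_i}-2\cdot\mathbf 1_{b=b_i})
 & \text{if } e\in J_i,\ i\geq1,\\
H & \text{otherwise.}
\end{cases}
\end{equation}
This is possible because each right-hand side is a function of $a$ plus a
function of $b$.

For distinct $y,y'\in Y$ and $S\subseteq E$, put
\[
F_{yy'}(S):=h^y(S)+h^{y'}(S)-v_\kappa(S).
\]
For $S\subseteq E$ and $Z\subseteq Y$, put
\[
Q(S\cup Z):=\sum_{y\in Z}h^y(S)-v_\kappa(S)-\sum_{yy'\subseteq Z}\min F_{yy'}
+M(|Z|-2)^2 .
\]
This function has degree at most 2, and $m^Q(ef)=-\kappa_{ef}$ for
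$ef\subseteq E$. When $Z=\{y,y'\}$, its value is $F_{yy'}(S)-\min F_{yy'}\geq0$.
When $|Z|\neq2$, its value is positive provided $M$ is large enough. Hence
$Q\in\Pos(E\cup Y)$.

\medskip

We now find zeros of $Q$. Return to the relation considered above. Say that
$(a_i,b_i)$ has \emph{type} $i$, and that every pair $(a,b)$ with $ab=0$ has type
0. Let $(a,b)$ have type $i$, and write $F:=F_{u_aw_b}$. By (\ref{eq:field}), the
number $h^{u_a}_e+h^{w_b}_e$ is at most $-H$ for $e\in J_i$, and at least $H$ for
$e\notin A\cup J_i$. Moreover,
\[
\Delta_eF(S)=h^{u_a}_e+h^{w_b}_e-\kappa_e(S),\qquad 0\leq\kappa_e(S)<H.
\]
So every minimizer of $F$ has the form $J_i\cup T$ with $T\subseteq A$. For such
sets,
\[
F(J_i\cup T)-F(J_i)=\sum_{e\in T}\big(\theta_e-\kappa_e(J_i)\big)-v_\kappa(T)
=\sum_{e\in T}g^{\pi_i}_e(\kappa)-v_\kappa(T).
\]
By Lemma \ref{lem:marg}, we obtain
\begin{equation}
\label{eq:zeros}
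Q(J_i\cup T\cup\{u_a,w_b\})=0\quad\text{for every initial segment $T$ of }\pi_i.
\end{equation}

\medskip

Finally, write $Q$ as a sum of extreme functions, and let $R$ be one of the
summands. By (P1), $R$ vanishes on all the sets in (\ref{eq:zeros}). Define a
matrix on $E$ by $\kappa'_{ef}:=-m^R(ef)$. Fix $e\in A$ and put
$\theta'_i:=\kappa'_e(J_i)+g^{\pi_i}_e(\kappa')$. Both $(\pi_i)_{<e}$ and
$(\pi_i)_{<e}\cup e$ are initial segments of $\pi_i$, so the corresponding
derivative of $R$ is zero. By (\ref{eq:der}), this reads
\[
m^R(e)+m^R(eu_a)+m^R(ew_b)=\theta'_i\qquad\text{whenever $(a,b)$ has type }i.
\]
For $i\geq1$, add these equations for $(a_i,b_i)$ and $(0,0)$, and subtract those
for $(a_i,0)$ and $(0,b_i)$. The left-hand sides cancel, and we get
$\theta'_i=\theta'_0$.

Thus $\kappa'$ satisfies every relation of the family, so
$\kappa'=\lambda_R\kappa$ for some real $\lambda_R$. The numbers $\lambda_R$ add
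up to 1. Hence one of them is positive, and $R/\lambda_R$ is the required
function.
\end{proof}

\subsection{A large family of rigid matrices}
We build matrices one block of rows at a time. Each new row records a marginal
vector of the part already built. A constant is added to keep the matrix
positive, so that the procedure can be repeated.

Let $K\geq1$ and $\ell\geq2$. Let $E$ be the disjoint union of blocks
$B_0,\ldots,B_K$, where $B_0=\{1,2\}$ and $|B_b|=\ell$ for $b\geq1$. We start with
$\kappa_{12}:=1$. Suppose that $\kappa$ is defined and positive on
$A_b:=B_0\cup\cdots\cup B_{b-1}$. Put
\[
\Lambda_b:=\max_{e\in A_b}\kappa_e(A_b).
\]
An element $o_b\in B_b$ and an order $\sigma_b$ on $A_b$ are fixed in advance. We
set $\pi_{o_b}:=\sigma_b$. For each other $j\in B_b$, we choose \emph{any} order
$\pi_j$ on $A_b$ with the same first element as $\sigma_b$. We then define
\begin{align}
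\kappa_{jj'}&:=\Lambda_b, && j,j'\in B_b,\ j\neq j',\label{eq:in}\\
\kappa_{je}&:=\Lambda_b+g_e^{\sigma_b}(\kappa)-g_e^{\pi_j}(\kappa),
&& j\in B_b,\ e\in A_b.\label{eq:cross}
\end{align}
If $e$ is the first element of $\sigma_b$, then $\kappa_{je}=\Lambda_b>0$.
Otherwise $g^{\sigma_b}_e(\kappa)>0$ and $g^{\pi_j}_e(\kappa)\leq\Lambda_b$, so
again $\kappa_{je}>0$. Hence $\kappa$ is positive on $A_b\cup B_b$, and the
construction continues.

\begin{example}
Take $B_1=\{3,4\}$, $B_2=\{5,6\}$, $o_1=3$, $o_2=5$, and let $\sigma_1,\sigma_2$
be the natural orders. There is no choice in the first step, and all off-diagonal
entries on $\{1,2,3,4\}$ equal 1. So $\Lambda_2=3$ and $g^{\sigma_2}=(0,1,2,3)$.
If $\pi_6$ lists the elements as $1,4,2,3$, then $g^{\pi_6}=(0,2,3,1)$, and we get
\[
(\kappa_{5e})_{e\leq4}=(3,3,3,3),\qquad(\kappa_{6e})_{e\leq4}=(3,2,2,5),
\qquad\kappa_{56}=3.
\]
\end{example}

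\begin{proposition}
\label{prop:many}
The construction yields
\[
\prod_{b=1}^K\big[((b-1)\ell+1)!\big]^{\ell-1}
\]
pairwise non-proportional matrices. Each of them is $t$-rigid, with
$t=K(3+\lceil\log_2\ell\rceil)$.
\end{proposition}
\begin{proof}
Each $j\in B_b\setminus o_b$ has $(|A_b|-1)!=((b-1)\ell+1)!$ possible orders.
Consider two different systems of choices, and the first block $B_b$ in which
they differ. The two matrices agree on $A_b$. By Lemma \ref{lem:marg} and
(\ref{eq:cross}), they differ in some row of $B_b$. Since $\kappa_{12}=1$ in both,
they are not proportional.

Now fix one of the matrices $\kappa$. For each $b\geq1$, write $o:=o_b$, choose
$e^*\in A_b$ with $\kappa_{e^*}(A_b)=\Lambda_b$, and take the following relations.
\begin{itemize}
\item[(i)] $A=\{e^*\}$, $J_0=A_b\setminus e^*$ and $J_1=\{o\}$.
\item[(ii)] $A=\{o\}$, and the $J_i$ are the singletons of
$(A_b\cup B_b)\setminus o$.
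\item[(iii)] Using binary labels, choose $\lceil\log_2\ell\rceil$ partitions
$(B',B'')$ of $B_b\setminus o$ which together separate all its pairs. For each of
them, $A=B'$, the $J_i$ are the singletons of $B''\cup o$, and all the orders are
equal.
\item[(iv)] $A=A_b$, and the $J_i$ are the singletons $\{j\}$ of $B_b$, the
order attached to $\{j\}$ being $\pi_j$.
\end{itemize}
There are $t$ relations in all, and $\kappa$ satisfies them by (\ref{eq:in}) and
(\ref{eq:cross}).

Let $\kappa'$ be any matrix satisfying them. The relations are linear, so after
subtracting a multiple of $\kappa$ we may assume $\kappa'_{12}=0$. We show by
induction that $\kappa'=0$. Suppose $\kappa'$ vanishes on the pairs of $A_b$.
Then (i) gives $\kappa'_{e^*o}=0$, and (ii) gives $\kappa'_{oe}=0$ for all
$e\in A_b\cup B_b$. Next, (iii) gives $\kappa'_{jj'}=\kappa'_{jo}=0$ for $j\in B'$
and $j'\in B''$, so $\kappa'$ vanishes on $B_b$. Lastly, all marginal vectors of
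$\kappa'$ on $A_b$ are zero, so (iv) gives $\kappa'_{ej}=\kappa'_{eo}=0$ for
$e\in A_b$ and $j\in B_b$. Thus $\kappa'$ vanishes on $A_b\cup B_b$.
\end{proof}

\section{The number of facets of the cut polytope}
Combining the two propositions gives our main result.

\begin{theorem}
\label{th:cut}
The number $f_n$ of facets of $\CUT_n$ satisfies
\[
\tfrac12n^2\ln n-\tfrac34n^2-o(n^2)\ \leq\ \ln f_n\ \leq\
\tfrac34n^2\ln n+O(n^2).
\]
In particular, with $d=\binom n2$, there is a constant $C$ such that
$(d/11)^{d/2}\leq f_n\leq(Cd)^{3d/4}$ for all large $n$.
\end{theorem}
\begin{proof}
We begin with the lower bound. Replacing $n$ by $n+1$ changes it by $o(n^2)$, so
it is enough to count the extreme rays of $\Pos([n])$. Put
\[
K:=\lceil n^{1/4}\rceil,\qquad
r:=2K\big(3+\lceil\log_2n\rceil\big)\big(\lceil\sqrt n\,\rceil+1\big),\qquad
\ell:=\Big\lfloor\frac{n-r-2}{K}\Big\rfloor .
\]
Then $r=O(n^{3/4}\log n)$ and $\ell\sim n^{3/4}$. Split $[n]$ into a set $E$ of
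size $2+K\ell$ and a set $Y$ of size at least $r$.

Proposition \ref{prop:lift} applies to every matrix of Proposition
\ref{prop:many}, and non-proportional matrices give different extreme rays.
Therefore
\[
\ln f_{n+1}\ \geq\ (\ell-1)\sum_{b=1}^K\ln\big[((b-1)\ell+1)!\big]
\ \geq\ \Big(1-\frac1\ell\Big)\sum_{a=1}^{(K-1)\ell}\ln a!\,.
\]
We have $n-(K-1)\ell=O(n^{3/4}\log n)$, and $\ln a!\leq n\ln n$ for $a\leq n$. So
the right-hand side equals $\sum_{a=1}^n\ln a!-O(n^{7/4}\log^2n)$. By Stirling's
formula,
\[
\sum_{a=1}^n\ln a!=\tfrac12n^2\ln n-\tfrac34n^2+O(n\log n),
\]
which proves the lower bound.

\medskip

For the upper bound, the map $x\mapsto(1-2x_{ij})$ sends $\CUT_n$ into the set
of positive semidefinite $n\times n$ matrices with unit diagonal. We bound the
volume of this set column by column. Suppose the leading $j\times j$ block $G$ is
given and positive definite, which is the case outside a null set. The part of
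the next column above the diagonal lies in the ellipsoid
$\{c\mid c^{T}G^{-1}c\leq1\}$. Since $\det G\leq1$, this ellipsoid has at most the
volume of the unit ball of $\R^j$, hence at most $(2\pi e/j)^{j/2}$. It follows
that
\[
\ln\vol(\CUT_n)\leq\sum_{j=1}^{n-1}\frac j2\ln\frac{2\pi e}{j}
=-\tfrac14n^2\ln n+O(n^2).
\]
As $\ln(d+1)!=n^2\ln n+O(n^2)$, Lemma \ref{lem:vol} gives the upper bound.

The last statement follows from $\ln d=2\ln n-\ln2+o(1)$ and $e^3/2<11$.
\end{proof}

The tight Bell correlation inequalities with $n$ settings per party are the
facets of
\[
L_n:=\conv\big\{ab^{T}\ \big|\ a,b\in\{-1,1\}^n\big\}\subseteq\R^{n\times n}.
\]

\begin{corollary}
The polytope $L_n$ has $2^{\Theta(n^2\log n)}$ facets.
\end{corollary}
\begin{proof}
The matrices of $L_n$ with unit diagonal form a face. Its vertices are the
matrices $aa^T$, so it is affinely isomorphic to $\CUT_n$. A polytope has at least
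as many facets as any of its faces, and the lower bound follows from Theorem
\ref{th:cut}. The upper bound follows from Lemma \ref{lem:vol}, since $L_n$ is
affinely isomorphic to a full-dimensional $0/1$-polytope in $\R^{n^2}$.
\end{proof}

\section{The case of $k$-additive capacities}
The derivatives of a 3-additive capacity are nonnegative functions of degree at
most 2, so Theorem \ref{th:cut} is relevant to each of them. To reach the right
order of growth, we must place about $n^{k-2}$ independently chosen extreme
quadratic functions in one extreme $k$-additive capacity.

\begin{theorem}
\label{th:cap}
For every fixed $k\geq3$, the polytope of $k$-additive capacities on $n$ elements
has $2^{\Theta(n^k\log n)}$ vertices.
\end{theorem}

Let $\mathcal M$ be the cone of set functions on $[n]$ which vanish at
$\emptyset$, have degree at most $k$, and have nonnegative derivatives. Each
nonzero element is positive at $[n]$. So $\mathcal M$ is pointed, and its extreme
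rays correspond to the vertices we want to count.

Let $\mathcal F_q$ be the set of extreme functions $Q\in\Pos([q])$ such that
$Q(\emptyset)=1$ and $Q(\{1\})=0$. The lower bound comes from the following
lemma.

\begin{lemma}
\label{lem:cap}
If $q\geq k-1$ and $(k-1)q+1\leq n$, then $\mathcal M$ has at least
$|\mathcal F_q|^{q^{k-2}}$ extreme rays.
\end{lemma}
\begin{proof}
We use polynomial notation, with Boolean variables
\[
x_1,\ldots,x_q,\qquad y_0,\ldots,y_q,\qquad a_{rj}\quad(r\in[k-3],\ j\in[q]).
\]
Any remaining variables are unused, and are set to 0 in all evaluations. For
$\alpha\in[q]^{k-3}$, put $a^\alpha:=\prod_ra_{r\alpha_r}$, and let $1_\alpha$ be
the assignment of the $a_{rj}$ in which exactly the variables of $a^\alpha$ equal
1. If $k=3$, there is a single $\alpha$, and $a^\alpha=1$.

Choose any functions $Q_{i\alpha}\in\mathcal F_q$, for $i\in[q]$ and
$\alpha\in[q]^{k-3}$. Put
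\[
P:=\prod_{e=1}^{k-1}(1-x_e),\qquad
W:=\sum_{e\geq2}x_e+\sum_{0\leq i<i'\leq q}y_iy_{i'}
+\sum_r\sum_{j<j'}a_{rj}a_{rj'},
\]
and define
\[
\nu:=y_0P(x)+\sum_{i=1}^q\sum_\alpha y_i\,a^\alpha\,Q_{i\alpha}(x)+x_1(1+MW)
+M'\Big(\sum_{e\geq2}x_e+\sum_{r,j}a_{rj}\Big).
\]
This function has degree at most $k$ and vanishes at the origin. Its derivatives
with respect to the $y_i$ are nonnegative. At $y=0$ they are
\begin{equation}
\label{eq:dy}
\Delta_{y_0}\nu=P(x),\qquad
\Delta_{y_i}\nu=\sum_\alpha a^\alpha Q_{i\alpha}(x)\quad(i\geq1).
\end{equation}
At the points where $W=0$, we have
\begin{equation}
\label{eq:dx}
\Delta_{x_1}\nu=1-y_0-\sum_{i\geq1}\sum_\alpha y_ia^\alpha\ \in\{0,1\}.
\end{equation}
Elsewhere $W\geq1$, so $\Delta_{x_1}\nu\geq0$ if $M$ is large. Once $M$ is fixed,
a large $M'$ makes all other derivatives nonnegative. Hence $\nu\in\mathcal M$.

\medskip

Write $\nu$ as a sum of extreme elements of $\mathcal M$, and let $R$ be a
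summand. By (P1), each derivative of $R$ vanishes wherever the same derivative of
$\nu$ does.

Consider first $\Delta_{y_0}R$ at $y=0$. It has degree at most $k-1$ in $(x,a)$.
By (\ref{eq:dy}), it vanishes as soon as one of $x_1,\ldots,x_{k-1}$ equals 1. So
it equals $\lambda P$ for a constant $\lambda$.

Consider next $\Delta_{y_i}R$ at $y=0$, for $i\geq1$. By (\ref{eq:dy}), it
vanishes for all $x$ whenever $a\leq1_\alpha$ and $a\neq1_\alpha$. Its value at
$a=1_\alpha$ is therefore the mixed derivative of $R$ with respect to $y_i$ and
the $k-3$ variables of $a^\alpha$, which has degree at most 2 in $x$. This
function of $x$ is nonnegative and vanishes at the zeros of $Q_{i\alpha}$. By
(P2), it equals $\lambda_{i\alpha}Q_{i\alpha}$ for a constant
$\lambda_{i\alpha}$.

We claim that all the $\lambda_{i\alpha}$ equal $\lambda$. Put
$\lambda_{0\alpha}:=\lambda$, and fix $\alpha$ and $i\in\{0,\ldots,q\}$. Let
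$\rho(y_i,x_1)$ be the value of $R$ when $a=1_\alpha$ and all other variables are
0. We have $\rho(1,1)=\rho(0,1)$ by (\ref{eq:dy}), and $\rho(1,1)=\rho(1,0)$ by
(\ref{eq:dx}). Hence
\[
\lambda_{i\alpha}=\rho(1,0)-\rho(0,0)=\rho(0,1)-\rho(0,0).
\]
The last expression does not depend on $i$, which proves the claim.

The constants $\lambda$ of the summands add up to 1, so some summand $R$ has
$\lambda>0$. The ray of this summand determines $R/\lambda$, and therefore all
the $Q_{i\alpha}$. Different choices of the $q^{k-2}$ functions thus give
different extreme rays.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cap}]
An extreme function of $\Pos([q])$ takes both a positive value and the value 0.
So it is positive at the tail and zero at the head of one of the $q2^q$ oriented
edges of the cube. For each oriented edge, fix a symmetry of the cube which takes
it to $(\emptyset,\{1\})$. These symmetries preserve $\Pos([q])$. Hence, by
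Theorem \ref{th:cut},
\[
|\mathcal F_q|\geq\frac{f_{q+1}}{q2^q}=2^{\Omega(q^2\log q)}.
\]
Lemma \ref{lem:cap} with $q=\lfloor(n-1)/(k-1)\rfloor$ now gives the lower bound.

For the upper bound, use the $D:=\sum_{j=1}^k\binom nj$ M\"obius coefficients as
coordinates. By (\ref{eq:der}), the inequalities defining $\mathcal M$ have $0/1$
normal vectors, and these span $\R^D$ because $\mathcal M$ is pointed. Together
with the origin, they are the vertices of a full-dimensional $0/1$-polytope. The
extreme rays of $\mathcal M$ are the inner normals of those facets of this
polytope which contain the origin. By Lemma \ref{lem:vol}, there are at most
$(D+1)!=2^{O(n^k\log n)}$ of them.
\end{proof}

A $k$-additive capacity is determined by its values on the $D$ nonempty sets with
at most $k$ elements, so at most $2^D$ such capacities are $\{0,1\}$-valued. For
$k=2$ these are all the vertices. By Theorem \ref{th:cap}, for $k\geq3$ they form
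only a fraction $2^{-\Theta(n^k\log n)}$ of the vertices.

\end{document}
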